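\documentclass[a4paper,oneside,12pt]{article}
\usepackage{amssymb,amsmath,amsthm}
\usepackage[colorlinks=true]{hyperref}
\newcommand{\E}{\mathbb E}
\newcommand{\PP}{\mathbb P}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\renewcommand{\leq}{\leqslant}
\renewcommand{\geq}{\geqslant}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{rek}[theorem]{Remark}
\newtheorem{exe}{Example}

\title{Harmonic Functions on Sparse Stationary Random Graphs}
\author{Claude}
\date{Autonomous unpublished manuscript}
\begin{document}
\maketitle

\begin{abstract}
A graph has subexponential expansion if its finite minors obtained by contracting connected sets of radius $r$ have average degree $e^{o(r)}$. We show that a stationary random graph with this property is hyperfinite if and only if its Radon--Nikodym cocycle is a minimal harmonic function. In particular, a reversible one is Liouville if and only if it is hyperfinite. Nothing is assumed about degrees or volume growth. Applications include an exact formula for the entropy, a characterization of the Poisson boundary as the only amenable boundary, and the Liouville property for all local limits of finite sphere packings in $\R^d$, which answers a question of Benjamini and Curien.
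\end{abstract}

\section{Introduction}

Benjamini and Curien \cite{BC12} proved that a random rooted graph which is stationary along the simple random walk and has subexponential volume growth is almost surely Liouville. Here we replace the volume of balls by the density $\nabla_r$ of the minors obtained by contracting connected sets of radius at most $r$. A graph has \emph{subexponential expansion} if $\nabla_r=e^{o(r)}$ (see Section \ref{defi} for the slightly weaker condition that we use). Planar graphs, graphs with an excluded minor and graphs sphere packed in $\R^d$ all have this property, however fast their balls grow. Our main result is

\begin{theorem}\label{main}
Let $(G,\rho)$ be a stationary random graph of subexponential expansion. Then $(G,\rho)$ is hyperfinite if and only if its Radon--Nikodym cocycle $x\mapsto\Delta(\rho,x)$ is almost surely a minimal harmonic function. In particular, if $(G,\rho)$ is reversible, then it is almost surely Liouville if and only if it is hyperfinite.
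\end{theorem}

A positive harmonic function is \emph{minimal} if every nonnegative harmonic function below it is proportional to it. A graph is \emph{Liouville} if its bounded harmonic functions are constant, that is, if the function $1$ is minimal. Hyperfiniteness is the measurable form of amenability. That it follows from minimality is classical, and the content of the theorem is the converse. The hypothesis cannot be relaxed to $\nabla_r=O(e^{\varepsilon r})$ for any fixed $\varepsilon>0$ (Proposition \ref{sharp}).
\medskip

One motivation comes from the last two questions of \cite{BC12}. They ask whether local limits of finite planar graphs, and more generally of finite graphs sphere packed in $\R^d$, are Liouville and have zero speed when the degrees are not bounded. The Liouville property in the planar case is part of the dichotomy theorem of Angel, Hutchcroft, Nachmias and Ray \cite{AHNR18}. There it is tied to the fact that two independent walks intersect infinitely often, which fails for $\Z^5$. In higher dimensions, \cite{BC11} and \cite{Lee18} establish $d$-parabolicity and $d$-dimensional conformal growth for limits of packings. We answer the question in every dimension.

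\begin{theorem}\label{limits}
Let $G_k$ be finite connected graphs, possibly random, such that $\nabla_r(G_k)\leq D_r$ for all $k$ and $r$, where $(D_r)$ is a fixed sequence with $\log D_r=o(r)$. Root them proportionally to the degree, and let $(G,\rho)$ be a local limit in distribution. Then almost surely $G$ is Liouville and the simple random walk on $G$ has zero speed. This applies in particular to all limits of finite graphs sphere packed in $\R^d$.
\end{theorem}

Theorem \ref{main} also describes the graphs that are not Liouville. Let $(X_n)$ be the simple random walk and $h$ its mean entropy. It was shown in \cite{BC12} that, for bounded degrees, the drift of $\log\Delta$ forces the walk on a non-reversible graph to be ballistic. In the hyperfinite case this drift accounts for all of the entropy.

\begin{theorem}\label{entropy}
Let $(G,\rho)$ be a stationary random graph of subexponential expansion with $\E[\log\deg(\rho)]<\infty$. Then it is hyperfinite if and only if
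$$h=-\E\big[\log\Delta(X_0,X_1)\big].$$
It is almost surely Liouville if and only if it is both reversible and hyperfinite.
\end{theorem}

Conditioning a reversible walk on its behavior at infinity destroys reversibility. Applying Theorem \ref{main} to the conditioned walk gives a criterion that needs no moment or entropy assumption (the terms are defined in Section \ref{bdry}).

\begin{theorem}\label{boundary}
A boundary of a reversible random graph of subexponential expansion is the Poisson boundary if and only if it is amenable.
\end{theorem}

We deduce in Corollary \ref{sphere} that the Poisson boundary of a non-Liouville reversible sphere packing, in any dimension, is given by the limit point of the walk. For circle packed unimodular triangulations with square integrable degree this is a theorem of \cite{AHNR16}. Theorem \ref{boundary} has counterparts for groups, under unique stationarity \cite[Theorem 9.2]{NS13} or under the rapid decay property and a moment condition \cite{ALSW}.
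\medskip

The usual entropy argument bounds the heat kernel from below by counting the vertices that the walk can reach. We obtain a lower bound in another way. If the heat kernel were exponentially small along typical trajectories, a random sample of trajectories inside a finite set would form an exponentially dense minor of small depth. Large degrees are handled by stopping the walk when its stationary weight first exceeds a given level, with an estimate that is uniform in the level.

The rest of this section contains the definitions. Section 2 gathers what we need about measured equivalence relations and proves an inequality for flows. Theorem \ref{main} is proved in Section 3, and Theorems \ref{entropy} and \ref{boundary} in Section 4. The last section treats local limits and sphere packings, and ends with some questions.

\subsection{Definitions}\label{defi}

Graphs are locally finite and may have loops and multiple edges. Rooted graphs are connected and have at least one edge. If $c(x,y)$ is the number of edges between $x$ and $y$, we set $\deg(x)=\sum_yc(x,y)$ and $P(x,y)=c(x,y)/\deg(x)$. The simple random walk $(X_n)$ is the chain with kernel $P$ started at the root. We write $B_G(x,r)$ for balls and $G[U]$ for the subgraph induced on $U\cap V(G)$. Paths may repeat vertices, and the \emph{interior} vertices of $(y_0,\dots,y_n)$ are $y_1,\dots,y_{n-1}$.

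A graph may carry a \emph{decoration}, that is, a function from $V(G)^2$ to a standard Borel space. A random rooted graph $(G,\rho)$, possibly decorated, is \emph{stationary} if $(G,X_1)$ has the law of $(G,\rho)$, and \emph{reversible} if $(G,X_1,X_0)$ has the law of $(G,X_0,X_1)$. The symbols $\PP$ and $\E$ refer to the graph and the walk together.

We always give the vertices independent uniform labels in $[0,1]$, which preserves both properties. Let $\Omega$ be the standard Borel space of rooted decorated graphs with distinct labels, up to isomorphism. We identify a vertex $x$ of $G$ with the point $(G,x)\in\Omega$. Vertex sets of graphs are then the classes of a countable Borel equivalence relation $\mathcal R$ on $\Omega$.

\begin{definition}
A stationary random graph is \emph{hyperfinite} if there are Borel equivalence relations $\mathcal R_1\subset\mathcal R_2\subset\dots\subset\mathcal R$ with finite classes such that almost surely the $\mathcal R_k$-class of $\rho$ increases to $V(G)$.
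\end{definition}

For reversible graphs this is the amenability of \cite[Section 8]{AL07}, called invariant amenability in \cite{AHNR18}.

A finite simple graph $H$ is a \emph{minor of depth $r$} of $G$ if there are disjoint sets $S_u\subset V(G)$, $u\in V(H)$, each inducing a connected graph of radius at most $r$, such that $S_u$ and $S_v$ are joined by an edge whenever $uv\in E(H)$. Let $\nabla_r(G)$ be the supremum of $|E(H)|/|V(H)|$ over these minors, replaced by $1$ if it is smaller than $1$. Such minors were introduced in \cite{PRS94}. The word ``expansion'' for the growth of $\nabla_r$ is that of \cite{NO12} and does not refer to the Cheeger constant.

\begin{definition}\label{subexp}
A stationary random graph has \emph{subexponential expansion} if there are Borel sets $U_n\subset\Omega$ such that almost surely
$$B_G(\rho,n)\subset U_n\ \text{ for all large }n,\qquad\text{and}\qquad n^{-1}\log\nabla_n(G[U_n])\longrightarrow0 .$$
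\end{definition}

The main case is $U_n=\Omega$. The sets $U_n$ allow us to ignore rare dense spots.

\begin{exe}
If $G$ is planar, or excludes some finite minor, then $\nabla_r(G)$ is bounded \cite{NO12}. If all its subgraphs with $N$ vertices have balanced separators of size $O(N^{1-\varepsilon})$, then $\nabla_r(G)$ is at most polynomial \cite{DN16}.
\end{exe}

\begin{exe}
Every vertex of a minor of depth $r$ has degree at most $|B_G(x,r+1)|$, where $x$ is a center of its set $S_u$. Suppose that $\log|B_G(\rho,n)|=o(n)$ almost surely. Choose a deterministic sequence $\varepsilon_n\to0$ so slowly that almost surely $|B_G(\rho,2n+1)|\leq e^{\varepsilon_nn}$ for large $n$. The sets $U_n=\{x:|B_G(x,n+1)|\leq e^{\varepsilon_nn}\}$ show that the expansion is subexponential.
\end{exe}

\section{Connections with other notions}

\subsection{Measured equivalence relations}

The facts in this subsection are standard. Let $(G,\rho)$ be stationary. If $\PP(\rho\in A)=0$ then $\PP(X_n\in A)=0$ for all $n$, so almost surely no vertex of $G$ lies in $A$. Hence \cite{FM77} there is a Borel function $\delta:\mathcal R\to(0,\infty)$, with $\delta(x,z)=\delta(x,y)\delta(y,z)$ on almost every graph, such that
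\begin{equation}\label{mtp}
\E\sum_yF(\rho,y)=\E\sum_yF(y,\rho)\,\delta(\rho,y)
\end{equation}
for all Borel $F\geq0$. We set
$$m(x)=\delta(\rho,x),\qquad \Delta(x,y)=\delta(x,y)\frac{\deg(x)}{\deg(y)},$$
$$Q(x,y)=P(x,y)\Delta(x,y)=\delta(x,y)P(y,x).$$
By \eqref{mtp},
\begin{equation}\label{rev}
\E\big[F(X_1,X_0)\big]=\E\sum_yQ(\rho,y)F(\rho,y)=\E\big[\Delta(X_0,X_1)F(X_0,X_1)\big].
\end{equation}
Thus $\Delta$ is the \emph{Radon--Nikodym cocycle} of \cite[Section 4]{BC12}, and $(G,\rho)$ is reversible exactly when $\Delta\equiv1$.

It also follows from \eqref{rev} that $Q$ is a Markov kernel on almost every graph, so that $\Delta(\rho,\cdot)$ is harmonic. Let $(Y_n)$ be the chain with kernel $Q$ started at $\rho$. It is the \emph{reversed walk}: as a process in $\Omega$ it is stationary, and $(Y_0,\dots,Y_n)$ has the law of $(X_n,\dots,X_0)$. On each graph the measure $m$ is $Q$-invariant, since $m(x)Q(x,y)=m(y)P(y,x)$. A function $f$ is $Q$-harmonic if and only if $f\Delta(\rho,\cdot)$ is harmonic. Therefore $\Delta(\rho,\cdot)$ is minimal if and only if all bounded $Q$-harmonic functions are constant.

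We use the Connes--Feldman--Weiss theorem \cite{CFW81} in the following form (see \cite{Kai97}). A stationary random graph is hyperfinite as soon as there are probability measures $\lambda_n(x,\cdot)$ on the class of $x$, Borel in both variables, such that almost surely
\begin{equation}\label{reiter}
\|\lambda_n(x,\cdot)-\lambda_n(y,\cdot)\|_1\longrightarrow0\quad\text{for all }x,y\in V(G).
\end{equation}

\begin{lemma}\label{cesaro}
Let $R$ be a Markov kernel on a countable set whose bounded harmonic functions are constant. Then $\lambda_n=n^{-1}\sum_{k<n}R^k$ satisfies \eqref{reiter}.
\end{lemma}

\proof By the Hahn--Banach theorem, $\mathbf 1_x-\mathbf 1_y$ lies in the $\ell^1$-closure of $\{u-uR:u\in\ell^1\}$. The operators $\lambda_n$ are contractions of $\ell^1$, and $\|(u-uR)\lambda_n\|_1\leq2\|u\|_1/n$.\endproof

\subsection{Flows and minors}

The only geometric input of the paper is the next inequality. It says that a graph without dense shallow minors cannot route a large, well spread flow along short paths.

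\begin{proposition}\label{flow}
Let $G$ be a finite graph, $n\geq1$ and $a,b:V(G)\to[0,1]$. Give each path $\gamma$ of length at most $n$ a weight $f(\gamma)\geq0$, and suppose that
\begin{itemize}
\item[(i)] for every $v$, the paths with $v$ as an interior vertex have total weight at most $1$;
\item[(ii)] for all $x,y$, the paths from $x$ to $y$ have total weight at most $a(x)b(y)$.
\end{itemize}
Then
$$\sum_\gamma f(\gamma)\leq385\,n\,\nabla_n(G)^2\sum_v\big(a(v)+b(v)\big).$$
\end{proposition}

The idea of extracting a minor from a flow by random sampling comes from Biswal, Lee and Rao \cite{BLR10}. Paths with a common end may overlap badly, and we deal with this by passing to a subdivision, as Korhonen and Lokshtanov do in \cite{KL23}. A recent result in the same spirit is Siebertz's bound on strong coloring numbers by a polynomial in $r$ and $\nabla_r$ \cite{Sie26}. We begin with the deterministic part.

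\begin{lemma}\label{almost}
Let $H$ be a simple bipartite graph with $V(H)\subset V(G)$. Suppose that each edge $uv$ of $H$ comes with a self-avoiding path $\gamma_{uv}$ of $G$ between $u$ and $v$, of length at most $n$ and with no interior vertex in $V(H)$. Suppose also that edges without a common end have disjoint paths. Then $|E(H)|\leq32\,\nabla_n(G)^2\,|V(H)|$.
\end{lemma}

\proof Put $D=\nabla_n(G)\geq1$ and suppose the contrary. After repeatedly deleting vertices of small degree, we may assume that $H$ is nonempty with all degrees at least $32D^2$. Call its sides $A$ and $B$, with $|A|\geq|B|$.

Keep each vertex of $B$ independently with probability $1/(4D)$, and let $B'$ be the resulting set. Let $A'$ consist of the vertices of $A$ with at least $4D$ neighbors in $B'$. For $u\in A$, the number of these neighbors is binomial with mean at least $8D$, so $u\in A'$ with probability at least $1/2$ by Chebyshev's inequality. Hence $|A'|-D|B'|$ has mean at least $|A|/2-|B|/4>0$. We fix an outcome with $|A'|>D|B'|$.

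Go through the vertices of $A'$ and assign to each one a pair of its neighbors in $B'$ that has not yet been used. If this always succeeds, the pairs form a simple graph on $B'$ with more than $D|B'|$ edges. If it fails at $u$, the pairs already used contain a complete graph on the $k\geq4D$ neighbors of $u$ in $B'$, and $(k-1)/2>D$. In both cases we get a simple graph $H'$ on a subset of $B$ with $|E(H')|>D|V(H')|$, in which each edge $vw$ has its own common neighbor $u\in A$.

Start with $S_v=\{v\}$ for $v\in V(H')$. For each edge $vw$ of $H'$, ordered arbitrarily and with assigned vertex $u$, add all of $\gamma_{uw}$ to $S_w$. Then follow $\gamma_{uv}$ from $v$, and add to $S_v$ the part that comes strictly before its first meeting with $\gamma_{uw}$. This part is nonempty since $v\notin\gamma_{uw}$, so $S_v$ and $S_w$ are adjacent. Each $S_v$ is a union of paths of length at most $n$ starting at $v$. For $v\ne w$, pieces taken from $\gamma_{uv}$ and $\gamma_{u'w}$ are disjoint, by hypothesis if $u\neq u'$ and by construction if $u=u'$, and $v$ lies on no path $\gamma_{u'w}$. So $H'$ is a minor of depth $n$, which contradicts the definition of $D$.\endproof

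\proof[Proof of Proposition \ref{flow}] Closed paths have total weight at most $\sum_va(v)$, and we discard them. Erasing the loops of the other paths preserves (i) and (ii), so we may assume that all paths are self-avoiding.

Let $p=1/(6n)$. Independently for each vertex $v$, declare it to be a source with probability $pa(v)$, a sink with probability $pb(v)$, and neither otherwise. Sources and sinks are called terminals. Then, independently for each source $x$ and sink $y$, choose at most one path from $x$ to $y$, taking $\gamma$ with probability $f(\gamma)/(a(x)b(y))$. This is possible by (ii). Altogether $\gamma$ is chosen with probability $p^2f(\gamma)$.

Reject a chosen path if one of its interior vertices is a terminal, or is interior to another chosen path with which it has no common end. Conditioning on $\gamma$ being chosen affects neither the status of the vertices other than its ends nor the choices made between such vertices. By (i), the conditional probability that $\gamma$ is rejected is therefore at most $n(2p+p^2)\leq1/2$.

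The remaining paths define a bipartite graph on the terminals, to which Lemma \ref{almost} applies. Taking expectations gives
$$\frac{p^2}2\sum_\gamma f(\gamma)\leq32\,\nabla_n(G)^2\,p\sum_v\big(a(v)+b(v)\big).$$
This is the claim with the constant $384$, to which we add the closed paths.\endproof

\section{The Liouville property}

We first turn Proposition \ref{flow} into a lower bound on transition probabilities. We then compare it with the exponential upper bound that holds when the tail $\sigma$-algebra is not trivial.

For the moment let $G$ be a fixed graph, $Q$ any Markov kernel moving along its edges, and $m$ a positive $Q$-invariant measure. Given $K,L,D\geq1$, call a path $(y_0,\dots,y_n)$ \emph{thin} if
\begin{equation}\label{thin}
\max_{t<n}\frac{m(y_t)}{m(y_0)}\leq L,\qquad\frac{m(y_n)}{m(y_0)}\geq\frac LK,\qquad Q^n(y_0,y_n)\leq\frac1{Kn^8D^4}.
\end{equation}
Give it the weight $\mu(y_0,\dots,y_n)=m(y_0)Q(y_0,y_1)\cdots Q(y_{n-1},y_n)$.

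\begin{proposition}\label{heat}
Let $C\subset V(G)$ be finite, $n\geq1$ and $D\geq\nabla_n(G[C])$. For all $K,L\geq1$, the thin paths of length $n$ contained in $C$ have total $\mu$-weight at most $2000\,m(C)/n^2$.
\end{proposition}

It is essential that the bound depends neither on $K$ nor on $L$.

\proof Put $M=n^4D^2$. For $j\in\Z$ let $C_j=\{x\in C:2^{j-1}<m(x)\leq2^j\}$ and $\ell_j=2^jL$. Let $\Gamma_j$ be the set of thin paths of length $n$ in $C$ that start in $C_j$. We apply Proposition \ref{flow} in $G[C]$ with
$$f_j=\frac{\mu\,\mathbf 1_{\Gamma_j}}{n\ell_j},\qquad a_j(x)=\frac{m(x)\mathbf 1_{C_j}(x)}{M\ell_j},\qquad b_j(y)=\frac{\mathbf 1\{\ell_j\leq2Km(y)\}}{KM}.$$
Both $a_j$ and $b_j$ take values in $[0,1]$. An interior vertex $v$ of a path of $\Gamma_j$ has $m(v)\leq\ell_j$. By invariance of $m$, the paths with $y_t=v$ have $\mu$-weight at most $m(v)$ for each $t$. This gives (i). If some path of $\Gamma_j$ goes from $x$ to $y$, then $\ell_j\leq2Km(y)$, and the $f_j$-weight of all such paths is at most
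$$\frac{m(x)Q^n(x,y)}{\ell_j}\leq\frac{m(x)}{\ell_jKM^2}=a_j(x)b_j(y).$$
This gives (ii). Consequently
$$\sum_j\mu(\Gamma_j)\leq385\,n^2D^2\sum_{v\in C}\sum_j\ell_j\big(a_j(v)+b_j(v)\big).$$
Now $\sum_j\ell_ja_j(v)=m(v)/M$, and summing a geometric series gives $\sum_j\ell_jb_j(v)\leq4m(v)/M$. The right-hand side is thus at most $1925\,m(C)/n^2$.\endproof

From now on $(G,\rho)$ is a stationary random graph, and $Q$ and $m$ are those of Section 2. The next lemma is one half of the classical entropy criterion \cite{Der80,KV83}. We include the proof to make clear that it needs no integrability.

\begin{lemma}\label{decay}
Let $(R,Z)$ be either $(P,X)$ or $(Q,Y)$. Almost surely, either the $R$-chain on $G$ started at $\rho$ has a trivial tail $\sigma$-algebra, or
$$\limsup_{n\to\infty}n^{-1}\log R^n(Z_0,Z_n)<0 .$$
In the first case all bounded $R$-harmonic functions on $G$ are constant.
\end{lemma}

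\proof Write $\mathrm P_x$ for the law of the chain started at $x$, $\mathcal T$ for its tail $\sigma$-algebra and $\theta$ for the shift. By the Markov property and backward martingale convergence, the limit
$$\kappa_k=\lim_{n\to\infty}\frac{R^{n-k}(Z_k,Z_n)}{R^n(Z_0,Z_n)}$$
exists almost surely, and for every cylinder $A=\{Z_1=z_1,\dots,Z_k=z_k\}$,
\begin{equation}\label{cyl}
\mathrm P_\rho(A\mid\mathcal T)=\kappa_k\,\mathrm P_\rho(A)\quad\text{on }A.
\end{equation}
In particular $0<\kappa_k<\infty$. Telescoping and the Chapman--Kolmogorov equation give
$$\prod_{j<k}\kappa_1\circ\theta^j=\kappa_k\leq\frac1{R^k(Z_0,Z_k)}.$$
The conditional mean of $R^n(Z_0,Z_n)/R^{n-1}(Z_1,Z_n)$ given $Z_0$ is at most $1$, so $\E[1/\kappa_1\mid Z_0]\leq1$ by Fatou's lemma. Hence $\log\kappa_1$ has an integrable negative part. By the ergodic theorem, $k^{-1}\log\kappa_k$ converges almost surely to $\eta=\E[\log\kappa_1\mid\mathcal I]$, where $\mathcal I$ is the $\theta$-invariant $\sigma$-algebra. For a stationary Markov chain, $\mathcal I\subset\sigma(Z_0)$ up to null sets. As $\log t\geq1-1/t$, we get $\eta\in[0,\infty]$.

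On $\{\eta>0\}$ the second alternative holds. On $\{\eta=0\}$ the nonnegative variable $\log\kappa_1+1/\kappa_1-1$ has integral at most $0$. So $\kappa_1=1$ there, and by invariance $\kappa_k=1$ for all $k$. For almost every $(G,\rho)$ with $\eta=0$, it follows from \eqref{cyl} that $\mathrm P_\rho(A\mid\mathcal T)$ has second moment $\mathrm P_\rho(A)^2$ and is therefore constant. Thus $\mathcal T$ is independent of all cylinders, so it is trivial.

Finally, if $\mathcal T$ is trivial and $f$ is bounded and harmonic, then the martingale $f(Z_n)$ has a constant limit and so is constant. Every vertex is visited with positive probability, so $f$ is constant.\endproof

\begin{lemma}\label{key}
Let $U_n\subset\Omega$ be Borel sets and $D_n\geq1$ be functions of $G$. Suppose that almost surely $B_G(\rho,n)\subset U_n$ for large $n$ and $\log D_n=o(n)$. Let $\mathcal E_n(K,L)$ be the event that $(Y_0,\dots,Y_n)$ lies in $U_n$ and satisfies \eqref{thin} with $D=D_n$. If there is a constant $c$ such that
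\begin{equation}\label{hyp}
\PP\big(\mathcal E_n(K,L)\big)\leq c/n^2\quad\text{for all }n,K,L\geq1,
\end{equation}
then the reversed walk on $G$ started at $\rho$ almost surely has a trivial tail $\sigma$-algebra.
\end{lemma}

\proof Let $\mathcal N$ be the event that $Q^n(Y_0,Y_n)$ decays exponentially. By Lemma \ref{decay} it is enough to show that $\PP(\mathcal N)=0$. On $\mathcal N$, for each $K$ there is an almost surely finite time $N_K$ such that, for all $n\geq N_K$, the path $(Y_0,\dots,Y_n)$ lies in $U_n$ and satisfies the third condition of \eqref{thin}. This time does not depend on $L$. Recall that $m(Y_0)=1$.

\emph{Bounded weights.} The process $1/\Delta(\rho,Y_n)$ is a positive martingale, so it is almost surely bounded. Since $m(Y_n)\geq\Delta(\rho,Y_n)/\deg(\rho)$, we have $\inf_nm(Y_n)>0$ almost surely. Suppose that $\mathcal N\cap\{\sup_nm(Y_n)<\infty\}$ has positive probability. Then for some $L$, with positive probability $\mathcal N$ holds and $1/L\leq m(Y_n)\leq L$ for all $n$. On this event $\mathcal E_n(L^2,L)$ occurs for all large $n$, which contradicts \eqref{hyp}.

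\emph{Unbounded weights.} Suppose that $\mathcal N\cap\{\sup_nm(Y_n)=\infty\}$ has probability $3\alpha>0$. First choose $n_0$ such that
$$\PP(\mathcal N,\ N_1>n_0)<\alpha\qquad\text{and}\qquad\sum_{n\geq n_0}c/n^2<\alpha .$$
Then choose $L\geq1$ so large that $T=\inf\{n:m(Y_n)>L\}$ satisfies $\PP(T<n_0)<\alpha$. With probability greater than $\alpha$, the event $\mathcal N$ holds and $N_1\leq n_0\leq T<\infty$. In this case $\mathcal E_T(1,L)$ occurs. But by \eqref{hyp} the union of the events $\mathcal E_n(1,L)$, $n\geq n_0$, has probability less than $\alpha$.\endproof

\proof[Proof of Theorem \ref{main}] If $\Delta(\rho,\cdot)$ is almost surely minimal, then Lemma \ref{cesaro} applies to $Q$, and $(G,\rho)$ is hyperfinite by \eqref{reiter}.

Conversely, suppose that $(G,\rho)$ is hyperfinite, and let $C$ be the $\mathcal R_k$-class of $\rho$. Given a Borel function $\varphi\geq0$, let each vertex $x$ distribute the mass $\varphi(x)$ over its $\mathcal R_k$-class proportionally to $\delta(x,\cdot)$. Then \eqref{mtp} reads
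$$\E[\varphi(\rho)]=\E\bigg[\frac1{m(C)}\sum_{x\in C}m(x)\varphi(x)\bigg].$$
Take $U_n$ from Definition \ref{subexp} and $D_n=\nabla_n(G[U_n])$. If $D_n=\infty$, thin paths have weight zero. Let $\varphi(x)$ be the probability that the first $n$ steps of the $Q$-chain from $x$ form a thin path that stays in $U_n$ and in the $\mathcal R_k$-class of $x$. This does not depend on the root, because \eqref{thin} involves only ratios of $m$. Proposition \ref{heat}, applied to $C\cap U_n$, gives
$$\PP\big(\mathcal E_n(K,L),\ Y_0,\dots,Y_n\in C\big)\leq2000/n^2 .$$
Letting $k\to\infty$ proves \eqref{hyp}. By Lemmas \ref{key} and \ref{decay}, the reversed walk has a trivial tail and all bounded $Q$-harmonic functions are constant. So $\Delta(\rho,\cdot)$ is minimal.\endproof

\begin{rek}\label{tail}
The proof shows that the two conditions of Theorem \ref{main} are also equivalent to the almost sure triviality of the tail of the reversed walk.
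\end{rek}

\section{Entropy and the Poisson boundary}

\subsection{The entropy formula}

Assume that $\E[\log\deg(\rho)]<\infty$. The mean entropies of the walk and of the reversed walk are
$$h=\lim_{n\to\infty}\frac1n\E\big[-\log P^n(X_0,X_n)\big],\qquad\check h=\lim_{n\to\infty}\frac1n\E\big[-\log Q^n(Y_0,Y_n)\big].$$
Each limit exists, is finite, and vanishes if and only if the corresponding chain almost surely has a trivial tail. This is \cite[Theorem 3.2]{BC12}, whose proof uses only stationarity, the Markov property and the finiteness of the entropy of one step. The identity \eqref{diff} below is classical for foliations, see \cite{Kai88}.

\proof[Proof of Theorem \ref{entropy}] For neighbors $x,y$ we have $Q(x,y)\leq1$ and $Q(y,x)\leq1$, so $1/\deg(y)\leq\Delta(x,y)\leq\deg(x)$. Thus $\log\Delta(X_0,X_1)$ is integrable. The pair $(Y_0,Y_n)$ has the law of $(X_n,X_0)$, and
$$Q^n(X_n,X_0)=\frac{P^n(X_0,X_n)}{\Delta(X_0,X_n)}\cdot\frac{\deg(X_0)}{\deg(X_n)}.$$
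Taking logarithms and expectations, and using the cocycle identity, we get
\begin{equation}\label{diff}
h=\check h-\E\big[\log\Delta(X_0,X_1)\big].
\end{equation}
By Remark \ref{tail}, $\check h=0$ if and only if $(G,\rho)$ is hyperfinite. This proves the first claim.

A reversible and hyperfinite graph is Liouville by Theorem \ref{main}. Conversely, let $G$ be almost surely Liouville. It is hyperfinite by Lemma \ref{cesaro}. Add $\deg(x)$ loops at each vertex $x$. This makes the walk lazy, and changes neither $\Delta$ nor the harmonic functions. By the zero-two law (see \cite[Section 3]{CPL16}), the tail and invariant $\sigma$-algebras of a lazy walk coincide, so the new graph has $h=0$. Then \eqref{diff} gives $\E[\log\Delta(X_0,X_1)]\geq0$ for the lazy walk. Since $\E[\Delta(X_0,X_1)]=1$, Jensen's inequality forces $\Delta\equiv1$.\endproof

\subsection{Amenable boundaries}\label{bdry}

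Let $(G,\rho)$ be reversible. We make no moment assumption.

\begin{definition}
A \emph{boundary} is a Borel rule that assigns a new decoration $\xi$ of $G$ to each trajectory $(G,(X_n)_{n\geq0})$, in such a way that $\xi$ is almost surely unchanged when the first step is deleted. It is \emph{amenable} if $(G,\xi,\rho)$ is hyperfinite. It is the \emph{Poisson boundary} if, for almost every $(G,\rho)$, every bounded shift-invariant function of the walk is almost surely a function of $\xi$.
\end{definition}

One should think of $(G,\xi,\rho)$ as the graph together with the point at infinity to which the walk converges. The following proof shows in particular that it is stationary.

\proof[Proof of Theorem \ref{boundary}] Let $(X_{-n})_{n\geq0}$ be a second simple random walk from $\rho$, independent of the first given $(G,\rho)$. By reversibility, $(X_n)_{n\in\Z}$ is a stationary process in $\Omega$. The decorated graph $Z_n=(G,\xi,X_n)$ is a fixed function of $(X_n,X_{n+1},\dots)$, so $(Z_n)_{n\in\Z}$ is stationary too.

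Given $(G,\rho)$, the second walk is independent of $\xi$. Hence $(Z_{-n})_{n\geq0}$ is the simple random walk on $(G,\xi,\rho)$. This is therefore a stationary random graph, and it has subexponential expansion since $(G,\rho)$ does. Its reversed walk is $(Z_n)_{n\geq0}$, that is, the original walk conditioned on $\xi$. By Theorem \ref{main}, the boundary is amenable if and only if almost every conditioned walk has only constant bounded harmonic functions.

If this holds, then for almost every $(G,\rho)$ each invariant event has conditional probability $0$ or $1$ given $\xi$. So $\xi$ is the Poisson boundary. Conversely, if $\xi$ is the Poisson boundary, conditioning on $\xi$ is the same as conditioning on the limit of the walk in the Martin boundary. The conditioned walk is then the Doob transform by the Martin kernel at the limit point, and this kernel is almost surely minimal \cite[Section 24]{Woe00}.\endproof

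\section{Applications}

\subsection{Limits of finite graphs}

A graph is \emph{sphere packed} in $\R^d$, or in the sphere $\mathbb S^d$, if its vertices correspond to closed round balls with disjoint interiors, and distinct neighbors correspond to tangent balls. Estimates of the following kind are well known, see \cite{PRS94,DN16}.

\begin{lemma}\label{packed}
If $G$ is sphere packed in $\R^d$, then $\nabla_r(G)\leq(8r+3)^d$.
\end{lemma}

\proof Let $H$ be a minor of depth $r$. Choose $u\in V(H)$ for which the largest ball of $S_u$ is as small as possible, and let $z$ and $s$ be the center and radius of this ball. Let $v$ be a neighbor of $u$. There is a path from that ball to a largest ball of $S_v$, with at most $4r+2$ vertices, running first in $S_u$ and then in $S_v$. The first ball of $S_v$ on this path with radius at least $s$ is preceded only by balls of radius at most $s$. It therefore comes within distance $(8r+1)s$ of $z$, and contains a ball of radius $s$ lying within distance $(8r+3)s$ of $z$. Comparing volumes, $u$ has at most $(8r+3)^d$ neighbors. Delete $u$ and repeat.\endproof

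\proof[Proof of Theorem \ref{limits}] The limit is reversible, so $Q=P$ and $m$ is proportional to the degree. Take $U_n=\Omega$ and the given sequence $D_n$. Proposition \ref{heat} with $C=V(G_k)$ shows that \eqref{hyp} holds for each $G_k$ with $c=2000$. The conditional probability of $\mathcal E_n(K,L)$ given the rooted graph depends only on the ball of radius $n+1$ around the root. Hence \eqref{hyp} passes to the limit, and $G$ is almost surely Liouville by Lemma \ref{key}.

For the speed, let $\mathrm d$ be the graph distance and $L_n=\E[\mathrm d(X_0,X_n)]$. Put $g(z)=\mathrm d(X_0,z)-\mathrm d(X_1,z)$, so that $|g|\leq1$. Stationarity, and then reversibility, give
$$L_{k+1}-L_k=\E\sum_zP^k(X_1,z)g(z)=-\E\sum_zP^k(X_0,z)g(z).$$
Average the two expressions and sum over $k<n$. With $\lambda_n=n^{-1}\sum_{k<n}P^k$ we obtain
$$\frac{L_n}n\leq\frac12\,\E\,\|\lambda_n(X_1,\cdot)-\lambda_n(X_0,\cdot)\|_1,$$
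which tends to $0$ by Lemma \ref{cesaro}. By the subadditive ergodic theorem, $\mathrm d(X_0,X_n)/n\to0$ almost surely. The last assertion of the theorem follows from Lemma \ref{packed}.\endproof

\begin{rek}
The theorem also holds for simple graphs rooted uniformly, even when the degree of the root is not uniformly integrable. The average degrees are at most $2D_1$, so Proposition \ref{heat} and Fatou's lemma give $\E[\deg(\rho)\mathbf 1_{\mathcal E_n(K,L)}]\leq4000D_1/n^2$ in the limit. The limit biased by $\deg(\rho)$ is thus a reversible graph satisfying \eqref{hyp}.
\end{rek}

\subsection{The boundary of a sphere packing}

Let $d\geq2$. An \emph{invariant packing} of $(G,\rho)$ is a Borel choice of a sphere packing of $G$ in $\mathbb S^d$ for each position of the root, such that moving the root changes the packing by a M\"obius transformation. It may depend on a decoration.

\begin{corollary}\label{sphere}
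Let $(G,\rho)$ be a reversible random graph with an invariant packing in $\mathbb S^d$, and suppose that almost surely $G$ is not Liouville. Then the balls visited by the walk almost surely converge to a point $\zeta\in\mathbb S^d$, and every bounded shift-invariant function of the walk is almost surely a function of $\zeta$.
\end{corollary}

\proof By Lemma \ref{decay}, almost surely $P^n(\rho,X_n)\leq e^{-\sqrt n}$ for large $n$. Only $O(n^{2d})$ balls have spherical radius at least $n^{-2}$. The probability that $X_n$ is one of them while $P^n(\rho,X_n)\leq e^{-\sqrt n}$ is therefore summable. So the radii along the walk are eventually less than $n^{-2}$, and the balls converge to a point $\zeta$. In particular the walk eventually leaves every finite set.

At most two balls contain $\zeta$. If there were any, the graph distance from $X_n$ to them would be a stationary sequence tending to infinity, which is impossible. Sending $\zeta$ to infinity thus gives a packing in $\R^d$, with centers $z_v$ and radii $r_v$, which is defined up to similarity and does not depend on the root. By Lemma \ref{packed} the expansion of $G$ is polynomial. The decoration
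$$\xi(x,y)=\big(r_y/r_x,\ |z_x-z_y|/r_x\big)$$
is a boundary, is a function of $\zeta$, and determines this packing up to similarity. By Theorem \ref{boundary}, it remains to verify \eqref{reiter} for $(G,\xi,\rho)$.

Regard $(z_v,r_v)$ as a point of the hyperbolic half-space $\R^d\times(0,\infty)$. Since the balls have disjoint interiors, each compact set contains finitely many of these points. Given a vertex $x$, pick $s$ with $\log(s/r_x)$ uniform in $[0,n]$, and then $z$ uniform in the Euclidean ball of radius $s$ around $z_x$. Let $\lambda_n(x,\cdot)$ be the law of a uniform vertex among those whose points are hyperbolically closest to $(z,s)$. The construction commutes with similarities, so $\lambda_n$ is a Borel function of the decorated graph. For fixed $x$ and $y$, the two laws of $s$ are at total variation distance $O(1/n)$, and $s\to\infty$ in probability. Hence the total variation distance between the two laws of $(z,s)$ tends to $0$, which gives \eqref{reiter}.\endproof

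\subsection{Sharpness}

By Theorem \ref{main}, a stationary random graph is Liouville if it is reversible, hyperfinite and of subexponential expansion. None of the three conditions can be dropped. The $3$-regular tree fails only to be hyperfinite. The grandfather graph of \cite[Example 1]{BC12} fails only to be reversible. There $\Delta$ takes the values $4,2,\frac12,\frac14$ on $1,1,2,4$ neighbors respectively, and Theorem \ref{entropy} gives $h=\frac78\log2$. For the third condition we have

\begin{proposition}\label{sharp}
For every $\varepsilon>0$ there is a reversible, hyperfinite, non-Liouville random graph of bounded degree with $\nabla_r(G)=O(e^{\varepsilon r})$. It is a local limit of its own finite subgraphs.
\end{proposition}

\proof The lamplighter group $(\Z/2\Z)\wr\Z^3$ is amenable, and its standard Cayley graph is not Liouville \cite{KV83}. Replace each edge by a path of length $\ell$, and choose the root proportionally to the degree in a fundamental domain. By amenability this reversible graph is hyperfinite, and it is the limit of subdivided F\o lner sets. Bounded harmonic functions extend linearly along the new paths. If $q$ is the degree of the Cayley graph, then $\nabla_r(G)\leq\sup_x|B_G(x,r+1)|=O(q^{r/\ell})$. It suffices to take $\ell$ large.\endproof

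\paragraph{Questions}
\begin{itemize}
\item Can a stationary random graph of subexponential expansion be Liouville without being reversible? By Theorem \ref{entropy} this would require $\E[\log\deg(\rho)]=\infty$.
\item Does Theorem \ref{main} still hold if the conditions of Definition \ref{subexp} are only required in probability?
\item Can a local limit of finite sphere packings in $\R^d$ carry a non-constant positive harmonic function?
\end{itemize}

\end{document}
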